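\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{thm*}{Theorem}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\LSym}{LSym}
\DeclareMathOperator{\bor}{bor}

\begin{document}

\title{The Equivariant and Motivic Cartan--Serre Theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cartan--Serre computation of the cohomology of Eilenberg--Mac~Lane
spaces is carried out in $RO(\Z/2)$-graded cohomology and in motivic
cohomology. Equivariantly, the mod $2$ cohomology ring of
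$K(\underline{\Z/2},V)$ is presented for every representation $V$.
Motivically, at every prime other than the characteristic, the
conjecture of Guillou and Weibel on unstable operations on $H^{n,i}$
with $n\ge 2i$ is proved, and over an algebraically closed field the
groups of unstable operations are determined for all $n$ and $i$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

In \cite{Serre}, Serre used the spectral sequence of the path-loop
fibration to compute the mod $2$ cohomology of Eilenberg--Mac~Lane
spaces, and in \cite{Cartan}, Cartan treated all primes $\ell$. Their
theorem lists all unstable cohomology operations. A basis of
$H^*(K(\Z/\ell,n);\Z/\ell)$ is given by the \emph{simple monomials}
in the classes $P^I\iota$, where $I$ is admissible of excess
$e(I)\le n$. Here a monomial is simple if even classes have exponent
less than $\ell$ and odd classes have exponent less than $2$.

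In \cite{Kro}, Kronholm constructed a Serre spectral sequence in
$RO(G)$-graded cohomology and applied it to projective bundles and
loop spaces for $G=\Z/2$, with a view toward motivic cohomology. The
purpose of the present paper is to solve Serre's original problem in
both theories. Both are bigraded, by degree and weight, and the
difficulty is that the path-loop fibration relates only
Eilenberg--Mac~Lane spaces of the same weight.

Let $K_G(n,i)$ represent $H^{n,i}(-;\underline{\Z/2})$, where $(n,i)$
denotes the $n$-dimensional representation containing $i$ sign
representations. The ring $H^{*,*}(K_G(1,1))$ and the stable
operations are found in \cite{HK}. Yi\u{g}it \cite{Yig} used
Kronholm's spectral sequence to treat $i=1$. Petersen \cite{Pet}
computed the homology, with named generators, for $i=1$ and $i=n$, and
showed in the remaining cases that it is exterior on cycles in a bar
spectral sequence. Our first result, proved as Theorem \ref{thm:eq},
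gives generators, bidegrees and cup products in every case.

\begin{thm*}
Let $0\le i\le n$ and $n\ge1$. Then $H^{*,*}(K_G(n,i))$ is free over
$H^{*,*}(pt)$ on the simple monomials in classes $x_I$ with
$e(I)\le n$. The bidegree of $x_I$ is obtained from $(n,i)$ by the rule
$$Sq^a\colon (v,w)\longmapsto
\bigl(v+a,\ \min\{2w,\ w+\lfloor a/2\rfloor,\ v\}\bigr).$$
The ring is presented by one relation for each $I$, which expresses
$x_I^2$ as an explicit linear combination of the generators.
\end{thm*}

Now let $k$ be a field in which $\ell$ is invertible, and let $K(n,i)$
represent motivic cohomology $H^{n,i}(-;\Z/\ell)$. Its cohomology is
the ring of unstable operations on smooth simplicial schemes.
Voevodsky \cite{V10} showed that for $n\ge2i$ its motive is a sum of
Tate motives; positive characteristic is treated in \cite{HKO}. He
also observed that his reduced powers, which send weight $w$ to
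$w+s(\ell-1)$, do not generate all operations. Guillou and Weibel
\cite{GW} studied a second family of reduced powers, sending weight
$w$ to $\ell w$. They classified the operations for $i=1$ and for
$n=1$, and conjectured an answer for $n\ge 2i$
\cite[Conjecture 9.3]{GW}. Let $y_I$ be the lift of $P^I\iota$ which
uses, at each step, the reduced power of smaller weight. The next
result, which is Theorem \ref{thm:GW}, proves their conjecture, with
no assumption on roots of unity.

\begin{thm*}
If $n\ge 2i\ge2$, then $H^{*,*}(K(n,i))$ is the free
graded-commutative $H^{*,*}(k)$-algebra on the lifts $y_I$ of the
generators of Cartan and Serre.
\end{thm*}

For $n<2i$ we know of no earlier conjecture. This range includes the
operations on \'etale cohomology $H^n_{et}=H^{n,n}$ with values in
motivic cohomology, and here the motivic and equivariant answers part
company. If $k$ is algebraically closed then
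$H^{*,*}(k)=\Z/\ell[\tau]$, and $K(n,i)\simeq K(n,n)$ for $n<i$. Since
weight zero is classical, the following main result, stated in full as
Theorem \ref{thm:main}, covers all bidegrees.

\begin{thm*}
Let $k$ be algebraically closed and $n\ge i\ge1$. As a complex over
$\Z/\ell[\tau]$, the motivic cochains of $K(n,i)$ are the tensor
product of the free module on the simple monomials in the $y_I$,
$e(I)\le n$, with an explicit list of elementary complexes whose
reduced cohomology is $\tau$-torsion. The list is empty if and only if
$n\ge 2i-1$.
\end{thm*}

For example, take $\ell=2$ and $n=i=2$. Equivariantly, the square of
the fundamental class lifts to weight $2$, and
$$\iota^2=\tau^2x_{Sq^2}+\rho\tau x_{Sq^1}+\rho^2\iota .$$
Motivically it lifts to weight $3$ and no lower, and Voevodsky's
$Sq^3\iota$ is a nonzero class killed by $\tau$. There is one
elementary complex for each of $Sq^3$, $Sq^5Sq^2$,
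$Sq^9Sq^4Sq^2,\dots$.

We bound weights from above by constructing operations, and from below
by pairing with Milnor's monomials. The lower bounds are modelled on
the circle products of Ravenel and Wilson \cite{Wil}, which are also
the tool of \cite{Pet}. The form of the main theorem follows Cartan's
description of integral homology, with $\tau$ in place of $\ell$. Its
proof uses the duality between Steenrod and Dyer--Lashof operations
familiar from \cite{Miller}, and an identification of the cochains
modulo $\tau$ with a derived symmetric algebra. Derived algebras and
their operations appear in a similar way in the computation of free
normed algebras modulo $(2,\tau)$ in \cite{BBDO}. The recent preprint
\cite{BH} concerns motivic Eilenberg--Mac~Lane spaces at the
characteristic, a case excluded here. We do not use it, and some
overlap with it in the range $n\ge2i$ is possible. For $n<2i$ we do
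not treat general fields, and we determine the torsion only
additively.

Section \ref{sec:prelims} contains the combinatorics of weights. The
equivariant theorem is proved in section \ref{sec:eq}, and the
conjecture of Guillou and Weibel in section \ref{sec:GW}. The main
theorem is proved in section \ref{sec:all}, using three technical
statements whose proofs are given in section \ref{sec:homotopical}.

\section{Preliminaries}
\label{sec:prelims}

This section fixes notation for the classical Steenrod algebra. Let
$\F=\Z/\ell$ and $K_n=K(\F,n)$. We write $\doteq$ for equality up to a
unit of $\F$.

A \emph{letter} is a symbol $\alpha=\beta^\epsilon P^s$ with $s\ge0$
and $\epsilon\in\{0,1\}$. When $\ell=2$ it stands for
$Sq^{2s+\epsilon}$. Its degree is $|\alpha|=2s(\ell-1)+\epsilon$ and
its \emph{height} is $h(\alpha)=2s+\epsilon$. A pair
$\beta^\epsilon P^s\,\beta^{\epsilon'}P^{s'}$ is admissible if
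$s\ge\ell s'+\epsilon'$. A word $I=\alpha_1\cdots\alpha_q$, with
$\alpha_j=\beta^{\epsilon_j}P^{s_j}$, is admissible if all adjacent
pairs are and $\alpha_q\ne P^0$. The symbols $I$, $J$, $J_1$ always
denote admissible words. Put $I'=\alpha_2\cdots\alpha_q$. The excess
is $e(I)=h(\alpha_1)-|I'|$, and $e(\emptyset)=0$. Thus
$e(I)+|I|=2(\ell s_1+\epsilon_1)$, and for $\alpha\ne P^0$
\begin{equation}\label{eq:adm}
\alpha J\text{ is admissible}\iff h(\alpha)\ge e(J)+|J|.
\end{equation}
In particular $e(I')\le e(I)$.

A family of classes is a \emph{simple system} for an algebra if its
simple monomials form a basis. We will often use the following
standard fact. In a graded-commutative Hopf algebra over $\F$, the
simple monomials in linearly independent homogeneous primitives are
linearly independent, and a combination of them is primitive only if
it is linear. They span a subalgebra if the span of the given
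primitives is closed under $\ell$th powers.

Let $\xi_j$ and $\tau_j$ be Milnor's generators of the dual Steenrod
algebra. For $\ell=2$ we mean $\tau_{j-1}=\zeta_j$ and
$\xi_j=\zeta_j^2$, where the $\zeta_j$ are Milnor's polynomial
generators. Milnor's coaction is multiplicative, and on the generators
$u_1$ and $u_2=\beta u_1$ of $H^*(B\Z/\ell)$ it is
\begin{equation}\label{eq:coaction}
u_1\mapsto u_1\otimes1+\sum_{j\ge0}u_2^{\ell^j}\otimes\tau_j,\qquad
u_2\mapsto\sum_{j\ge0}u_2^{\ell^j}\otimes\xi_j .
\end{equation}
Put $r_j=s_j-\ell s_{j+1}-\epsilon_{j+1}$ and
$\omega_I=\prod_j\tau_{j-1}^{\epsilon_j}\xi_j^{r_j}$, so that
$e(I)=\sum(2r_j+\epsilon_j)$. By \cite[Lemma 8]{Milnor}, in each degree
the matrix $\langle P^I,\omega_J\rangle$ is triangular with units on
the diagonal. We call it the Milnor matrix. All its principal
submatrices are invertible.

Now fix $i\ge0$ and define the \emph{weight} of a word by
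$$w(\emptyset)=i,\qquad w(I)=w(I')+(\ell-1)\min\{s_1,w(I')\}.$$
The letter $\alpha_j$ is \emph{small} if
$s_j<w(\alpha_{j+1}\cdots\alpha_q)$ and \emph{large} otherwise. A word
is small if all its letters are. Only finitely many small words have a
given weight.

Give $\xi_j$ and $\tau_j$ the \emph{value} $\ell^j$. The number of
factors of $\omega_I$ other than $\tau_0$ is
$$m(I)=s_1-(\ell-1)(s_2+\dots+s_q).$$
Let $\mu(I)$ be the sequence of their values in decreasing order,
followed by infinitely many $1$'s. The first part of the next lemma is
the reason that our upper and lower bounds will agree.

\begin{lemma}\label{lemma:weights}\leavevmode
\begin{enumerate}
\item $w(I)$ is the sum of the first $i$ terms of $\mu(I)$.
\item The first letter of $I$ is small if and only if $m(I)<i$. In
that case $I$ is small and $w(I')-s_1=i-m(I)$.
\item If $J$ is small, then $e(J)+|J|\le 2w(J)$.
\end{enumerate}
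\end{lemma}

\begin{proof}
For $j\ge1$, the monomial $\omega_I$ has $s_j-\ell s_{j+1}$ factors of
value $\ell^j$. Hence $\mu(I)$ is obtained from $\mu(I')$ by
multiplying the first $m(I)$ terms by $\ell$. These terms of $\mu(I')$
have sum $\sum\ell^{j-1}(s_j-\ell s_{j+1})=s_1$, and the later terms
equal $1$. Assume (1) for $I'$. If $m(I)<i$, then
$w(I')=s_1+i-m(I)$, and the sum of the first $i$ terms grows by
$(\ell-1)s_1$. If $m(I)\ge i$, then $w(I')\le s_1$, and the sum is
multiplied by $\ell$. This proves (1), and also (2), because
$m(I')\le m(I)$. For (3), a nonempty small word has
$w(J)=w(J')+(\ell-1)s_1\ge\ell s_1+1$.
\end{proof}

Thus every admissible word is a string of large letters followed by a
small word. When $i\ge1$, (3) and \eqref{eq:adm} show that any large
letter may precede a small word.

If $e(I)\le n$, the \emph{$n$-factors} of $I$ are the factors of
$\omega_I$ together with $n-e(I)$ dummy factors of value $1$. Their
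number $N=n-\sum r_j$ satisfies $N\ge n/2$ and $N\ge m(I)$, and their
values are the first $N$ terms of $\mu(I)$.

\section{Cohomology of Equivariant Eilenberg--Mac~Lane Spaces}
\label{sec:eq}

In this section $G=\Z/2$ and $\ell=2$. Recall from \cite{HK,Kro} that
$H^{*,*}(pt)$ is the sum of $\F[\rho,\tau]$, with $|\rho|=(1,1)$ and
$|\tau|=(0,1)$, and a $\tau$-divisible torsion ideal, the bottom cone.
The bottom cone lies in bidegrees $(v,w)$ with $v-w\ge2$.

For a $G$-CW complex $X$ there is a multiplicative map to Borel
cohomology, $\bor\colon H^{v,w}(X)\to H^v_G(X)$. It sends $\tau$ to $1$
and $\rho$ to the generator $t$ of $H^1(BG)$. Let
$r\colon H^*_G(X)\to H^*(X^G)[t]$ be the restriction. Say that
$x\in H^v_G(X)$ has \emph{weight at most $w$} if $r(x)$ has degree at
most $w$ in $t$.

\begin{lemma}\label{lemma:lift}
For $w\ge0$, a class in $H^v_G(X)$ lifts to $H^{v,w}(X)$ if and only
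if it has weight at most $w$.
\end{lemma}

\begin{proof}
The map $\bor$ is an isomorphism for the pair $(X,X^G)$, whose cells
are free. On
$H^{v,w}(X^G)=\bigoplus_{j=0}^wH^{v-j}(X^G)\rho^j\tau^{w-j}$ its image
consists of the polynomials of degree at most $w$. Now compare the two
long exact sequences of the pair.
\end{proof}

Let $x\in H^v_G(X)$ have weight at most $w$, and let $0\le a\le v$.
Let $c$ be the integer in $[0,v-a+1]$ nearest to
$w-\lfloor a/2\rfloor$, and define
$$D^a_w(x)=\sum_{j=0}^a\binom{-c}{j}t^jSq^{a-j}x .$$

\begin{lemma}\label{lemma:D}
$D^a_w(x)$ has weight at most $\min\{2w,\,w+\lfloor a/2\rfloor,\,v\}$.
\end{lemma}

\begin{proof}
The class $D^a_w(x)$ is a homogeneous component of $(1+t)^{-c}Sq(x)$.
If $r(x)=\sum_{j\le w}x_jt^j$, then
$$r(D^a_wx)=\sum_{j\le w}\ \sum_{s\le a}\binom{j-c}{s}Sq^{a-s}(x_j)\,t^{j+s}.$$
A nonzero term with $j\ge c$ has $s\le j-c$, so its exponent is at
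most $2w-c$. There is no such term if $c=v-a+1$, since then
$a-s>v-j=|x_j|$. A term with $j<c$ has exponent at most $c+a-1$, and
there is no such term if $c=0$. We obtain the bound $2w$ if $c=0$, the
bound $w+\lfloor a/2\rfloor$ if $0<c\le v-a$, and the bound $v$ if
$c=v-a+1$. In each case this is the least of the three numbers.
\end{proof}

Let $K=K_G(n,i)$, with $0\le i\le n$ and $n\ge1$. The fundamental
class identifies the Borel construction with $K_n\times BG$, so
$H^*_G(K)=H^*(K_n)[t]$. The formula above for the cohomology of a
trivial $G$-space and the Yoneda lemma give
$$K^G\simeq\prod_{j=0}^iK_{n-j},\qquad r(\iota)=\sum_{j=0}^it^j\iota_{n-j}.$$
For $e(I)\le n$ define numbers $w_G(I)$ and classes
$d_I\in H^{n+|I|}_G(K)$ as follows. Put $w_G(\emptyset)=i$ and
$d_\emptyset=\iota$. If $I=Sq^aI'$ and $w=w_G(I')$, put
$$w_G(I)=\min\{2w,\ w+\lfloor a/2\rfloor,\ n+|I'|\},\qquad d_I=D^a_w(d_{I'}).$$
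By the two lemmas, $d_I$ lifts to weight $w_G(I)$. Let
$U_n\subseteq H^*(K_n)$ be the span of the $Sq^I\iota$. Since
$d_I\equiv Sq^I\iota$ modulo $t$, the $d_I$ are an $\F[t]$-basis of
$U_n[t]$. So there are unique $\gamma_{IJ}\in\F$, computable from the
classical Adem relations, with
$$d_I^2=\sum_J\gamma_{IJ}\,t^{\,n+2|I|-|J|}\,d_J .$$

\begin{thm}\label{thm:eq}
For any lifts $x_I\in H^{n+|I|,\,w_G(I)}(K)$ of the $d_I$, the simple
monomials in the $x_I$ are a basis of $H^{*,*}(K)$ over $H^{*,*}(pt)$.
The lifts can be chosen so that
$$H^{*,*}(K)=H^{*,*}(pt)[\,x_I: e(I)\le n\,]\Big/
\Bigl(x_I^2=\sum_J\gamma_{IJ}\,\rho^{\,n+2|I|-|J|}\,\tau^{*}x_J\Bigr).$$
Here the exponents of $\tau$ are determined by homogeneity, and are
nonnegative whenever $\gamma_{IJ}\neq0$. If $n\ge2i$, this is the
polynomial algebra on the $x_I$ with $e(I)<n$.
\end{thm}

The proof rests on a computation on the fixed set.

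\begin{lemma}\label{lemma:wG}
If $I$ has $N$ $n$-factors, then $w_G(I)$ is the sum of the
$\min\{i,N\}$ largest of their values.
\end{lemma}

\begin{proof}
The sum $T(I)$ of all $N$ values is $n$ if $I$ is empty. Otherwise it
is $2s_1+\epsilon_1+n-e(I)=n+|I'|$. By Lemma \ref{lemma:weights}(1),
the claim is that $w_G(I)=\min\{w(I),T(I)\}$. The function
$g(x)=x+\min\{x,s_1\}$ is increasing, so by induction
$w_G(I)=\min\{w(I),\,g(T(I')),\,T(I)\}$. The difference $T(I)-T(I')$
is the degree of the second letter of $I$, or zero if there is none.
It is at most $s_1$ by admissibility, and at most $T(I')$ because
$e(I')\le n$. Hence $g(T(I'))\ge T(I)$.
\end{proof}

\begin{prop}\label{prop:fixed}
Let $\phi_I$ be the coefficient of $t^{w_G(I)}$ in $r(d_I)$. The
$\phi_I$ are a basis of $\Phi=\bigoplus_{j=0}^iU_{n-j}$.
\end{prop}

\begin{proof}
Let $S=\F[\zeta_0,\zeta_1,\dots]$, graded by $|\zeta_j|=2^j$, and let
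$S^m$ be the span of the products of $m$ variables. The pairing
$\langle\theta\iota_m,f\rangle=\langle\theta,f|_{\zeta_0=1}\rangle$
identifies $S^m$ with the graded dual of $U_m$. So the graded dual of
$\Phi$ is $V=\bigoplus_{j\le i}S^{n-j}z^j$, where $|z|=0$. For
$f\in V$, let $\hat f$ be the power series obtained by substituting
$z=\sum_{j\ge0}\zeta_j$. Let $\pi\colon U_n[t]\to\Phi$ be $r$ followed
by setting $t=1$. The coaction on $t$ is $\sum t^{2^j}\otimes\zeta_j$,
so the Cartan formula gives
\begin{equation}\label{eq:adjoint}
\langle\pi x,f\rangle=\langle x|_{t=1},\hat f\rangle .
\end{equation}

Regard $\zeta_0^{n-e(J)}\omega_J\in S^n$ as the product of the
$n$-factors of $J$, the dummy factors being $\zeta_0$. Define $f_J$ by
replacing the $\min\{i,N\}$ factors of largest value according to the
rules
$$\zeta_j\longmapsto z_j=z+\zeta_0+\dots+\zeta_{j-1},\qquad
\xi_j=\zeta_j^2\longmapsto z_j^2+zz_{j+1}.$$
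Each replacement is linear in $z$, so $f_J\in V$. The top degree of
each replacement is the degree of the original factor minus its value.
By Lemma \ref{lemma:wG}, $f_J$ is concentrated in degrees at most
$u(J)=n+|J|-w_G(J)$. On the other hand
$\hat z_j=\sum_{l\ge j}\zeta_l$, so $\hat f_J$ is
$\zeta_0^{n-e(J)}\omega_J$ plus terms of higher degree.

The element $\pi d_I$ is $\phi_I$, which has degree $u(I)$, plus terms
of higher degree. Thus if $u(I)=u(J)$, then
$$\langle\phi_I,f_J\rangle=\langle\pi d_I,f_J\rangle=\langle d_I|_{t=1},\hat f_J\rangle.$$
Since $d_I|_{t=1}$ is $Sq^I\iota$ plus terms of lower degree, this
vanishes for $|I|<|J|$, and it is an entry of the Milnor matrix for
$|I|=|J|$. So the $\phi_I$ are linearly independent.

The map $f\mapsto\hat f$ is injective, because $\sum\zeta_j$ is
transcendental over any finite set of the variables. By
\eqref{eq:adjoint}, $\pi$ maps onto the finite-dimensional space
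$\Phi/\Phi^{>u}$ for every $u$. Hence each nonzero homogeneous element
of $\Phi$ is the lowest term of a linear combination of the $\pi d_I$.
As the $\phi_I$ are independent, that lowest term is a combination of
the $\phi_I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
We use the cohomological form of the criterion of Behrens and Wilson
\cite[Lemma 2.8]{BW}. Let $H$ be the $G$-spectrum representing our
theory, and let $(v_\nu,w_\nu)$ be the bidegrees of the simple
monomials in the $x_I$. The $Sq^I\iota$ are a simple system for
$H^*(K_n)$, and by Proposition \ref{prop:fixed} the $\phi_I$ are a
simple system for $H^*(K^G)$. In particular $v_\nu-w_\nu$ tends to
infinity, and the monomials define a map of $H$-modules
$$H\wedge K_+\longrightarrow\prod_\nu\Sigma^{v_\nu,w_\nu}H\simeq\bigvee_\nu\Sigma^{v_\nu,w_\nu}H.$$
It is an underlying equivalence. On the homotopy of geometric fixed
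points it is a map of bounded below free $\F[\tau/\rho]$-modules.
Modulo $\tau/\rho$ this map is evaluation on the simple monomials in
the $\phi_I$, so it is an isomorphism. The map of $H$-modules is
therefore an equivalence. Only finitely many $\nu$ contribute to a
given bidegree $(v,w)$, since such a $\nu$ has $v_\nu\le v$ or
$v_\nu-w_\nu\le v-w-2$. This proves the first claim.

It follows that the kernel $\mathfrak n$ of $\bor$ is generated by the
bottom cone, so it is $\tau$-divisible. Expanding $x_I^2$ in the basis
and applying $\bor$ shows that the stated relation holds modulo
$\mathfrak n$, with nonnegative exponents. The only generator in it of
the same degree as $x_I^2$ is $x_J$ with $J=Sq^{n+|I|}I$. Its
coefficient is a power of $\tau$, and $J$ determines $I$. By induction
on degree we may therefore change $x_J$ by an element of $\mathfrak n$
so that the relation holds exactly. The relations reduce every
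monomial to a combination of simple ones, so they give a presentation.

If $n\ge2i$, then $n+|I|\ge2w_G(I)$ for all $I$. Hence $c=0$ in the
definition of the above $d_J$, and the relation reads $x_I^2=x_J$.
\end{proof}

For $n=i=1$ we have $d_{Sq^1}=\iota^2+t\iota$, and we recover the
relation $a^2=\rho a+\tau b$ in the cohomology of the twisted
projective space used in \cite{Kro}.

\section{The Conjecture of Guillou and Weibel}
\label{sec:GW}

From now on $k$ is a field in which $\ell$ is invertible, $i\ge1$, and
spaces are simplicial presheaves on smooth $k$-schemes with the
Nisnevich topology. By the norm residue theorem \cite{V11}, $\F(w)$ is
the truncation in degrees $\le w$ of the derived direct image of the
\'etale sheaf $\mu_\ell^{\otimes w}$. Hence
$$C(X)=\bigoplus_{w\ge0}R\Gamma(X,\F(w))$$
is an $E_\infty$-algebra, graded by weight, with cohomology
$H^{*,*}(X)$. For a letter $\alpha$, let $\alpha_S$ be the
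corresponding Steenrod operation of this algebra \cite{May,GW}. It
multiplies weights by $\ell$ and vanishes in degrees less than
$h(\alpha)$. In degree $h(\alpha)$ it is the $\ell$th power, provided
that $\epsilon=0$ or $\ell=2$. Let $\alpha_V$ be Voevodsky's stable
operation \cite{V03}, which raises weights by $s(\ell-1)$. Define
$$y_I\in H^{n+|I|,\,w(I)}(K(n,i))$$
by applying to the fundamental class the operation $\alpha_V$ for each
small letter of $I$ and $\alpha_S$ for each large letter.

If $k$ is algebraically closed, then $H^{*,*}(k)$ is $\M=\F[\tau]$
with $|\tau|=(0,1)$, and setting $\tau=1$ gives \'etale cohomology. We
call this realization. The realization of $H^{*,*}(K(n,i))$ is
$H^*(K_n)$, since $K(n,i)$ is \'etale locally the constant space
$K_n$. Both $\alpha_S$ and $\alpha_V$ realize to the classical
operation $\alpha$; see \cite{BJ,GW}.

\begin{lemma}\label{lemma:test}
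Let $k$ be algebraically closed and $e(J)\le n$. Suppose that $n\ge2i$
or that $J$ is not small. Then there is an $\M$-linear map
$\lambda_J\colon H^{n+|J|,*}(K(n,i))\to\M$, lowering weights by
$w(J)$, such that
\begin{equation}\label{eq:detect}
\lambda_J(y_I)\doteq\langle P^I,\omega_J\rangle
\quad\text{whenever $|I|=|J|$ and $w(I)=w(J)$.}
\end{equation}
\end{lemma}

\begin{proof}
By \cite[\S6]{V03}, the cohomology of the geometric classifying space
$B\mu_\ell$ is free on the monomials $u_1^\epsilon u_2^j$, where
$|u_1|=(1,1)$ and $|u_2|=(2,1)$. That of $\bP^\infty$ is free on the
$u_2^j$, and both spaces satisfy the K\"unneth formula. To each
$n$-factor of $J$ attach a space, a test class and a monomial:
$$\begin{array}{c|ccc}
\text{factor}&\text{space}&\text{test class}&\text{monomial}\\ \hline
\xi_j&\bP^\infty&u_2&u_2^{\ell^j}\\
\tau_j&B\mu_\ell&u_1&u_2^{\ell^j}\\
\text{dummy}&B\mu_\ell&u_1&u_1
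\end{array}$$
Each test class has weight $1$, and the weight of each monomial is the
value of the factor. By hypothesis there are at least $i$ factors.
Keep $i$ factors of largest value. For the others, use instead the
constant spaces $\mathbb{CP}^\infty$ and $B\Z/\ell$, whose classes
have weight $0$.

Let $T$ be the product of all these spaces. The product of the test
classes is a map $T\to K(n,i)$. Let $\lambda_J$ be pullback along this
map, followed by the coefficient of the product of the monomials. That
product has weight $w(J)$ by Lemma \ref{lemma:weights}(1). Equation
\eqref{eq:detect} can be checked after realization, where it follows
from \eqref{eq:coaction}.
\end{proof}

\begin{thm}\label{thm:GW}
If $n\ge2i$, then $H^{*,*}(K(n,i))$ is free over $H^{*,*}(k)$ on the
simple monomials in the $y_I$ with $e(I)\le n$. For $\ell=2$ it is the
polynomial algebra on the $y_I$ with $e(I)<n$. For $\ell$ odd it is
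the free graded-commutative algebra on the $y_I$ with $e(I)<n$, or
with $e(I)=n$ and $\epsilon_1=1$.
\end{thm}

\begin{proof}
By \cite[Corollary 3.28]{V10} and \cite[Theorem 3.2]{HKO}, the reduced
motive of $K(n,i)$ with coefficients in $\F$ is a direct sum of Tate
motives $\F(w)[v]$ with $v\ge2w$ and $w\ge i$. The space $K(n,i)$ is
compatible with extension of the base field \cite[\S2.3]{HKO}.

First let $k$ be algebraically closed. By realization, the number of
summands with a given $v$ is $\dim\tilde H^v(K_n)$. So
$H=H^{*,*}(K(n,i))$ is a Hopf algebra which is free over $\M$, and
$H/\tau$ has the Poincar\'e series of $H^*(K_n)$. The $y_I$ are
primitive, because their realizations are. By Lemma \ref{lemma:test}
and the invertibility of the principal submatrices of the Milnor
matrix, those with $e(I)\le n$ are linearly independent in $H/\tau$.
Hence so are their simple monomials, which form a basis by a count of
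dimensions.

For general $k$, the splitting has finitely many summands for each
$v$, so $H$ is free over $H^{*,*}(k)$. This ring is $\F$ in weight
zero, and $H\otimes_{H^{*,*}(k)}\F$ does not change on passing to the
algebraic closure. So the simple monomials are again a basis.

Finally, $n+|I|\ge2w(I)$ for all $I$. A word of excess $n$ therefore
begins with a large letter, and $y_I=y_{I'}^\ell$ if $\epsilon_1=0$ or
$\ell=2$. This gives the algebra structure.
\end{proof}

\section{Operations in All Bidegrees}
\label{sec:all}

In the rest of the paper $k$ is algebraically closed. Tensor products
and duals are taken over $\M$, and a bar denotes reduction modulo
$\tau$. Dual classes are given the same bidegree, so on a dual complex
the differential lowers degree and $\tau$ lowers weight.

For a letter $\alpha=\beta^\epsilon P^s$, let $\alpha^*$ be the
Dyer--Lashof operation $\beta^{1-\epsilon}Q^s$, which means
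$Q^{2s+\epsilon-1}$ if $\ell=2$. It raises homological degree by
$|\alpha|-1$ and multiplies weight by $\ell$. For any word
$\Theta=\alpha_1\cdots\alpha_q$ put
$\Theta^*=\alpha_1^*\cdots\alpha_q^*$. Call $\Theta$ \emph{reversed}
if none of its adjacent pairs is admissible. Call it
\emph{$v$-allowable} if
$$h(\alpha_j)>v+\sum_{l>j}(|\alpha_l|-1)\quad\text{for all }j.$$
This says that when $\Theta^*$ is applied to a class of degree $v$, no
step vanishes by instability.

The \emph{elementary complex} $X(v,w,f)$ is built from symbols $a$,
$b$, $b'$ of bidegrees $(v,w)$, $(v-1,w+f)$, $(\ell v-2,\ell(w+f))$.
For $v$ odd it is free over $\M$ on the $b^r$ and $ab^r$ with $r\ge0$,
and
$$d(ab^r)=\tau^fb^{r+1}.$$
For $v$ even it is free on the $a^jb^\epsilon b'^r$ with
$0\le j<\ell$, $\epsilon\in\{0,1\}$ and $r\ge0$, and
$$d(a^jb'^r)=j\tau^fa^{j-1}bb'^r,\qquad
d(a^{\ell-1}bb'^r)=\tau^{(\ell-1)f}b'^{r+1}.$$
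The remaining basis elements are cycles. In both cases the complex is
the sum of $\M$ and of two-term complexes given by a power of $\tau$.

\begin{thm}\label{thm:main}
Let $n\ge i\ge1$, and let $F$ be the free $\M$-module on the simple
monomials in the $y_I$ with $e(I)\le n$. There is an equivalence of
complexes over $\M$
$$C(K(n,i))\simeq F\otimes\bigotimes_{(\Theta,J)}
X\bigl(n+|J|+|\Theta|-q,\ \ \ell^qw(J),\ \ \ell^q(\ell-1)(i-m(J))\bigr)^\vee .$$
Here $J$ runs over the small words with $e(J)>n$, and $\Theta$ runs
over the $(n+|J|)$-allowable words, of length $q\ge0$, such that
$\Theta$ followed by the first letter of $J$ is reversed. Moreover $F$
maps isomorphically to $H^{*,*}(K(n,i))$ modulo torsion.
\end{thm}

Only finitely many factors contribute to each weight, so the K\"unneth
formula gives every group $H^{v,w}(K(n,i))$.

\begin{cor}
Let $n\ge i\ge1$. A classical operation lifts to an operation
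$H^{n,i}\to H^{*,w}$ if and only if it is a linear combination of
simple monomials in the $P^I\iota$ whose factors have weights $w(I)$
adding up to at most $w$. The module $H^{*,*}(K(n,i))$ is free if and
only if $n\ge2i-1$.
\end{cor}

\begin{proof}
The first claim restates the last sentence of the theorem. For the
second, a small word has $e(J)\le2m(J)+1\le2i-1$, with equality for
$J=\beta P^{i-1}$.
\end{proof}

The proof of the theorem needs three statements which are proved in
the next section. For an augmented $E_\infty$-algebra $B$, let
$\Sigma B=\M\otimes_B\M$, and similarly over $\F$. The suspension
$\sigma\colon\tilde H^{v,w}(B)\to\tilde H^{v-1,w}(\Sigma B)$ kills
products and commutes with Steenrod operations up to sign.

\begin{lemma}\label{lemma:EM}
If $n\ge i$, then $C(T)\otimes C(K(n,i))\simeq C(T\times K(n,i))$ for
every space $T$, and $\Sigma C(K(n+1,i))\simeq C(K(n,i))$.
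\end{lemma}

Put $C(n,i)=C(K(n,i))$ for $n\ge i$, and $C(n,i)=\Sigma C(n+1,i)$ for
every integer $n<i$. The latter algebras are auxiliary. They map to
$C(K(n,i))$, but not by an equivalence. Each $C(n,i)$ is an infinite
suspension, hence also an $E_\infty$-coalgebra, and its dual
$C_*(n,i)$ is an $E_\infty$-algebra. Applying $\sigma$ repeatedly,
starting from large $n$, defines primitive classes
$y_I\in H^{*,*}C(n,i)$ for all $I$ and $n$.

Let $\LSym$ be the derived symmetric algebra over $\F$ \cite{BM,Rak}.
For $w\ge1$ put
$$L(v,w)=\bigoplus_{d\ge0}\LSym^d(\F[2w-v])[-2dw],$$
with the $d$th summand in weight $dw$. This is an $E_\infty$-algebra
with a generator $x$ of bidegree $(v,w)$, and
$\Sigma L(v+1,w)\simeq L(v,w)$. Let $g$ be the class dual to $x$.

\begin{lemma}\label{lemma:Priddy}\leavevmode
\begin{enumerate}
\item If $v\ge2w$, the cohomology of $L(v,w)$ has the simple system
$\{P^Ix\}$, where $e(I)\le v$, and $I$ is empty or its last letter has
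$s\ge w$.
\item If $1\le v<2w$, the homology of $L(v,w)^\vee$ has the simple
system of primitives $\{\Theta^*g\}$, where $\Theta$ is reversed and
$v$-allowable, and $\Theta$ is empty or its last letter has $s<w$.
\end{enumerate}
\end{lemma}

\begin{prop}\label{prop:modtau}
There are $E_\infty$-maps $L(v,w)\to C(v,w)/\tau$, compatible with
$\Sigma$ and sending $x$ to the fundamental class. Composed with the
maps induced by the stable operations $y_J$, they give for every
integer $n$ an equivalence
$$\bigotimes_{J\ \mathrm{small}}L(n+|J|,w(J))\simeq C(n,i)/\tau .$$
\end{prop}

Since these equivalences are compatible with $\Sigma$, their duals are
equivalences of $E_\infty$-algebras. We now find the orders of the
classes $y_I$. Put
$$f(I)=\begin{cases}\infty&\text{if }e(I)\le n,\\
(\ell-1)\max\{0,\,i-m(I)\}&\text{if }e(I)>n,\end{cases}$$
with the convention $\tau^\infty=0$.

\begin{prop}\label{prop:split}
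Let $n\ge0$. Then $\tau^{f(I)}y_I=0$, and the resulting map
$$D=\bigoplus_I\M/\tau^{f(I)}\longrightarrow H^{*,*}C(n,i)$$
is a split injection of bigraded $\M$-modules.
\end{prop}

\begin{proof}
Let $\alpha$ be the first letter of $I$. Then
$\alpha_Sy_{I'}\doteq\tau^{(\ell-1)\max\{0,i-m(I)\}}y_I$. For large
$n$ this follows from Lemma \ref{lemma:weights}(2), since realization
is injective in each bidegree by Theorem \ref{thm:GW}. It then follows
for all $n$ by applying $\sigma$. The left side vanishes if $e(I)>n$,
which proves the first claim.

For the second, it suffices to construct, for each $J$ with $f(J)>0$,
a map $\lambda_J\colon H^{n+|J|,*}C(n,i)\to\M/\tau^{f(J)}$ which
lowers weights by $w(J)$ and satisfies \eqref{eq:detect}. Indeed, the
resulting endomorphism of $D$ is invertible modulo $\tau$, by the
triangularity of the Milnor matrix. It is therefore onto, and so
invertible, as $D$ is finite in each bidegree. If $J$ is not small,
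then $e(J)\le n$ and Lemma \ref{lemma:test} applies.

Let $J$ be small, and put $n'=n-e(J)$ and $i'=i-m(J)\ge1$. We claim
that there is a homogeneous $\M$-linear map
$$\kappa\colon\tilde H^{n',*}C(n',i')\to\M/\tau^{f(J)}$$
sending the fundamental class $\iota$ to $1$. The source is
concentrated in weights $\ge i'$. If $n'\ge0$, then $\iota$ is not
torsion, because its image in $H^{n'}(K_{n'})$ is nonzero. Having
minimal weight, it is part of a basis modulo torsion, and $\kappa$
exists. Suppose $n'<0$, so that $f(J)=(\ell-1)i'$. For $d<\ell$ the
functor $\LSym^d$ is the ordinary graded symmetric power. By
Proposition \ref{prop:modtau}, every class modulo $\tau$ of weight
less than $\ell i'$ is thus a polynomial in the $\bar y_I$, and lifts.
So $\tau\colon H^{*,w-1}\to H^{*,w}$ is injective for $w<\ell i'$, and
$\tau^{f(J)-1}\iota\ne0$. Choose a linear form $\kappa_0$ in weight
$\ell i'-1$ taking this class to $1$. For $y$ of weight $w<\ell i'$
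set $\kappa(y)=\kappa_0(\tau^{\ell i'-1-w}y)\,\tau^{w-i'}$, and let
$\kappa$ vanish in higher weights. This proves the claim.

Now form the space $T$ of Lemma \ref{lemma:test} using only the
factors of $\omega_J$, with a constant space for $\tau_0$ and
geometric spaces for the other $m(J)$ factors. The product of the test
classes has bidegree $(e(J),m(J))$. The product of the monomials has
degree $e(J)+|J|$ and weight $w(J)-i'$. For large $p$, multiplication
by the product of the test classes is a map
$T_+\wedge K(p,i')\to K(p+e(J),i)$. It induces a map of augmented
$C(T)$-algebras
$$C(T)\otimes C(p+e(J),i)\longrightarrow C(T)\otimes C(p,i').$$
If $|I|=|J|$ and $w(I)=w(J)$, the coefficient of the product of the
monomials in the image of $y_I$ is
$\doteq\langle P^I,\omega_J\rangle\iota$, by realization and
\eqref{eq:coaction}. Suspending $p-n'$ times in augmented
$C(T)$-algebras gives a map $C(n,i)\to C(T)\otimes C(n',i')$ with the
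same property. Let $\lambda_J$ be this map, followed by the
coefficient of the product of the monomials, followed by $\kappa$.
\end{proof}

From here on $n\ge1$ is arbitrary. Let $Z$ be the homology of
$C_*(n,i)/\tau$. By Proposition \ref{prop:modtau} it is a tensor
product of Hopf algebras $Z_J$, indexed by the small words, and each
$Z_J$ is closed under Dyer--Lashof operations. Let $g_J\in Z_J$ be
dual to $\bar y_J$. Let $P\subseteq Z$ be the space of primitives
annihilated by all $\bar y_I$ with $e(I)\le n$. Then $P=\bigoplus P_J$
with $P_J\subseteq Z_J$, and Lemma \ref{lemma:Priddy} describes the
summands.
\begin{itemize}
\item If $n+|J|\ge2w(J)$, then $e(J)\le n$ by Lemma
\ref{lemma:weights}(3). The dual of $Z_J$ is generated by classes
$\bar y_I$ with $e(I)\le n$, so $P_J=0$.
\item If $n+|J|<2w(J)$, then $P_J$ has as a basis the classes
$\Theta^*g_J$ of Lemma \ref{lemma:Priddy}(2), with $g_J$ itself
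omitted if $e(J)\le n$.
\end{itemize}
Write $J_1\prec J$ if $w(J_1)<w(J)$, or if $w(J_1)=w(J)$ and
$|J_1|>|J|$. An element of $P$ has \emph{leading term} $z\in P_J$ if
it is a unit multiple of $z$ plus elements of the $P_{J_1}$ with
$J_1\prec J$. Let $\cJ$ be the set of small words with $e(J)>n$.

\begin{lemma}\label{lemma:leading}
For $J=\alpha_1J'\in\cJ$ there are chains $a_J,b_J\in C_*(n,i)$ with
$da_J=\tau^{f(J)}b_J$, such that $\bar a_J$ and $\bar b_J$ lie in $P$
and have leading terms $g_J$ and $\alpha_1^*g_{J'}$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:split} to $C(n-1,i)$, for which $f(J)$ has
the same value. Complexes over $\M$ are formal, so the projection to
the summand indexed by $J$ is induced by a chain map to the two-term
resolution of $\M/\tau^{f(J)}$. Dualize this map and apply the
homology suspension. We obtain chains with $da_J=\tau^{f(J)}b_J$ and
\begin{equation}\label{eq:dual}
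\langle y_I,a_J\rangle\equiv\delta_{IJ}\pmod{\tau^{f(J)}}\quad\text{for all }I.
\end{equation}
Being suspensions, $\bar a_J$ and $\bar b_J$ are primitive. Every
cocycle vanishes on $b_J$. So both classes lie in $P$. The only class
$g_{J_1}$ occurring in $\bar a_J$ is $g_J$, and none occurs in
$\bar b_J$. Dyer--Lashof operations multiply weights by $\ell$, so
$\bar a_J$ has leading term $g_J$.

Put $w=w(J')$. The weight of $b_J$ is $w(J)+f(J)=\ell w$. Apart from
terms in the $P_{J_1}$ with $w(J_1)<w$, the class $\bar b_J$ is
therefore a sum of terms $c\,\alpha^*g_{J_1}$ with $c\in\F$ and
$w(J_1)=w$. Here $\alpha=\beta^\epsilon P^s$ satisfies $s<w$,
$h(\alpha)>n+|J_1|$ and $|\alpha|+|J_1|=|J|$. We claim that $c\ne0$ if
and only if $P^J$ occurs in the admissible expansion of
$\alpha P^{J_1}$.

Put $h=h(\alpha)$. Push $a_J$ and $b_J$ forward along $y_{J_1}$ to
$C_*(n+|J_1|,w)$, and suspend them to chains $a,b$ in $C_*(h-1,w)$.
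The class $\bar b$ is primitive, has weight $\ell w$, and is
annihilated by all the $\bar y_I$. So it is a combination of single
operations on $g_\emptyset$ and $g_\beta$, the only generators of
weight $w$. An operation on $g_\beta$, which has degree $h$, would
need a letter of degree $|\alpha|-1$, and such a letter is not
$h$-allowable. The component in $P_\emptyset$ is the suspension of the
component of $\bar b_J$ in $P_{J_1}$, by the construction of the
equivalence in Proposition \ref{prop:modtau}. As Dyer--Lashof
operations are stable, $\bar b\doteq c\,\alpha^*g_\emptyset$.

Let $f'=(\ell-1)(w-s)$. By Proposition \ref{prop:split} there is a
cochain $\varphi\in C(h-1,w)$ of weight $\ell w$ with
$d\varphi=\tau^{f'}y_\alpha$. Then
$$\tau^{f(J)}\langle\varphi,b\rangle\doteq\tau^{f'}\langle y_\alpha,a\rangle .$$
For reasons of weight, $\langle\varphi,b\rangle$ is a scalar and
$\langle y_\alpha,a\rangle$ is homogeneous of weight $f(J)-f'<f(J)$.
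Modulo $\tau^{f(J)}$, the latter is
$\doteq\langle\alpha_Vy_{J_1},a_J\rangle$. By Theorem \ref{thm:GW} for
large $n$, and then by applying $\sigma$, the class $\alpha_Vy_{J_1}$
is a combination of the $y_I$ whose coefficients are the classical
ones times powers of $\tau$. So \eqref{eq:dual} shows that
$c\,\langle\bar\varphi,\alpha^*g_\emptyset\rangle$ is, up to a unit,
the coefficient of $P^J$ in $\alpha P^{J_1}$. The factor
$\langle\bar\varphi,\alpha^*g_\emptyset\rangle$ is nonzero, as one
sees from the special case $(n,i,J,J_1)=(h-1,w,\alpha,\emptyset)$.
This proves the claim.

By the Adem relations, $P^J$ occurs in $\alpha P^{J_1}$ only if
$J=\alpha J_1$ or $h(\alpha_1)>h(\alpha)$. The first case gives the
term $\alpha_1^*g_{J'}$ with nonzero coefficient. In the second case
$|J_1|>|J'|$, so $J_1\prec J'$.
\end{proof}

The last ingredient is a form of Kudo's transgression theorem; compare
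\cite[\S3]{May}.

\begin{lemma}\label{lemma:Kudo}
Let $da=\tau^fb$ in $C_*(n,i)$, where $f\ge1$ and $a$ has bidegree
$(v,w)$ with $v\ge1$. The following hold up to units.
\begin{enumerate}
\item If $h(\alpha)>v$, there are chains with
$da_1=\tau^{\ell f}b_1$ which reduce to $\alpha^*\bar a$ and
$\alpha^*\bar b$.
\item There is a chain map $X(v,w,f)\to C_*(n,i)$ which modulo $\tau$
takes each basis monomial to the corresponding product. Here $b'$
corresponds to $\alpha^*\bar b$ with $h(\alpha)=v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the two-term complex on $a$ and $b$. Its extended powers
$(Y^{\otimes j})_{h\Sigma_j}$ map to $C_*(n,i)$. The $\ell$th extended
power becomes acyclic when $\tau$ is inverted, so it is a sum of
two-term complexes, in each of which the target has greater weight
than the source. Modulo $\tau$ its homology has the following basis:
the $\alpha^*\bar a$ with $h(\alpha)>v$, in weight $\ell w$; the
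$\alpha^*\bar b$ with $h(\alpha)\ge v$, in weight $\ell(w+f)$; and one
mixed class, which is $\bar a\bar b^{\ell-1}$ for $v$ odd and
$\bar a^{\ell-1}\bar b$ for $v$ even. By weight, classes of the first
kind are sources and classes of the second kind are targets. For
degree reasons, the target with $h(\alpha)=v$ is paired with the mixed
class, and then $\alpha^*\bar a$ is paired with $\alpha^*\bar b$. This
proves (1).

For $v$ odd, the map in (2) is obtained by multiplying $Y$ by the
powers of the cycle $b$. For $v$ even, the $j$th extended power with
$0<j<\ell$ is the two-term complex on $a^j$ and $a^{j-1}b$, and we
have just found a two-term complex on $a^{\ell-1}b$ and $b'$. Multiply
all of these by the powers of the cycle $b'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the following classes, where $J\in\cJ$ and $\Theta$ followed
by the first letter of $J$ is reversed:
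\begin{equation}\label{eq:basis}
\begin{aligned}
&\Theta^*\bar a_J&&\text{for $\Theta$ $(n+|J|)$-allowable},\\
&\Theta^*\bar b_J&&\text{for $\Theta$ $(n+|J|-1)$-allowable}.
\end{aligned}
\end{equation}
By Lemma \ref{lemma:leading} their leading terms are $\Theta^*g_J$ and
$\Theta^*\alpha_1^*g_{J'}$. These belong to our basis of $P$. In the
first case this uses \eqref{eq:adm} and Lemma \ref{lemma:weights}(3),
which show that the last letter of $\Theta$ has $s<w(J)$.

Every basis element $\Theta^*g_J$ of $P$ arises in this way exactly
once. This is clear if $\Theta$ is empty, so let
$\Theta=\Theta_0\alpha$. If $\alpha J$ is admissible, then
$\alpha J\in\cJ$, and the element is the leading term of
$\Theta_0^*\bar b_{\alpha J}$. Otherwise \eqref{eq:adm} gives
$e(J)>h(\alpha)-|J|>n$, and it is the leading term of
$\Theta^*\bar a_J$. So \eqref{eq:basis} is a basis of $P$. As $P$ is
closed under $\ell$th powers, \eqref{eq:basis} is a simple system for
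the sub-Hopf algebra $A\subseteq Z$ generated by $P$.

Next we group this simple system according to the pairs $(\Theta,J)$
in the theorem. Each pair gives classes $a=\Theta^*\bar a_J$ and
$b=\Theta^*\bar b_J$. Any remaining member of \eqref{eq:basis} comes
from a word which is $(n+|J|-1)$-allowable but not
$(n+|J|)$-allowable. Cutting at the rightmost letter where this fails,
we write it uniquely as $\Theta_1^*\alpha^*b$, with $b$ as above and
$h(\alpha)=|a|$. If $\alpha=\beta^\epsilon P^s$, then $\alpha^*b$ has
degree $2(\ell s+\epsilon)-2$. The letter preceding $\alpha$ must have
height greater than this and less than $2(\ell s+\epsilon)$, so it
acts as the $\ell$th power. The same then holds for each earlier
letter. Thus the remaining members attached to $(\Theta,J)$ are the
$b^{\ell^j}$ with $j\ge1$ if $|a|$ is odd, and the $b'^{\ell^j}$ with
$j\ge0$ if $|a|$ is even, where $b'=\alpha^*b$.

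The simple monomials in the classes attached to $(\Theta,J)$ are
therefore exactly the basis monomials of the elementary complex
$X_{\Theta,J}$ named in the theorem. Applying Lemma
\ref{lemma:Kudo}(1) $q$ times, and then Lemma \ref{lemma:Kudo}(2),
gives a chain map $X_{\Theta,J}\to C_*(n,i)$. Modulo $\tau$, the
product of these maps is an isomorphism from $\bigotimes X_{\Theta,J}$
onto $A$.

It remains to treat $F$. The quotient of $H^{*,*}C(n,i)$ by its
torsion is a Hopf algebra which is free over $\M$. By Proposition
\ref{prop:split}, the primitives $y_I$ with $e(I)\le n$ are linearly
independent in its reduction modulo $\tau$. Hence so are their simple
monomials, and $F\to C(n,i)$ has a retraction. Its dual is a map
$F^\vee\to C_*(n,i)$, where $F^\vee$ is free on the dual basis.

The map $Z\to F^\vee/\tau$ is the quotient by the ideal generated by
$P$. We check this on each factor $Z_J$, using Lemma
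\ref{lemma:Priddy}. If $n+|J|\ge2w(J)$, both quotients are all of
$Z_J$. If $n+|J|<2w(J)$, no word of excess at most $n$ is obtained by
putting large letters before $J$. Both quotients are then spanned by
the simple monomials in $g_J$ if $e(J)\le n$, and are trivial if
$e(J)>n$. Since $Z$ is free over $A$, the product map
$$F^\vee\otimes\bigotimes X_{\Theta,J}\longrightarrow C_*(n,i)$$
is an equivalence modulo $\tau$. So is its adjoint
$C(n,i)\to F\otimes\bigotimes X_{\Theta,J}^\vee$. Weights are bounded
below, so the adjoint is an equivalence. The reduced cohomology of
each $X_{\Theta,J}^\vee$ is torsion, which gives the last claim.
\end{proof}

\section{Homotopical Details}
\label{sec:homotopical}

This section supplies the three proofs that were postponed. They use
only the results of sections \ref{sec:prelims} and \ref{sec:GW}.

\begin{proof}[Proof of Lemma \ref{lemma:EM}]
Let $\cD$ be the category of effective motives with coefficients in
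$\F$, and let $N_n$ be the reduced motive of $K(n,i)$. For $n\ge i$
the space $K(n+1,i)$ is locally connected, because $\F(i)$ has no
cohomology sheaves above degree $i$. It is thus the classifying space
of $K(n,i)$, and $N_{n+1}$ has the bar filtration, with quotients
$N_n^{\otimes j}[j]$ for $j\ge1$.

We first show that $N_n$ lies in the localizing subcategory $\cD(1)$.
By the bar filtration it suffices to treat $n=i$. The space $K(i,i)$
is $\mathbb A^1$-equivalent to the presheaf of sets
$Q=\F_{tr}(\mathbb G_m^{\wedge i})$. For a presheaf $E$, let
$E^\sharp(X)$ be the colimit of $E(U)$ over the open neighborhoods $U$
of $X\times\{0,1\}$ in $X\times\mathbb A^1$. By \cite[\S2]{Sus}, $Q$
is rationally contractible: there is a map $Q\to Q^\sharp$ whose
restrictions at $0$ and $1$ are zero and the identity. Let $E\in\cD$
be right orthogonal to $\cD(1)$. By the Gysin triangle $E$ inverts
dense open immersions. So $E\to E^\sharp$ is an equivalence, and the
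two restrictions $E^\sharp\to E$ are homotopic. By naturality, every
map from $Q$ to the underlying space of $E$ is homotopic to a
constant. Hence $N_i$ is left orthogonal to all such $E$, and lies in
$\cD(1)$.

Let $\cT_a$ be the thick subcategory generated by $\F(1),\dots,\F(a)$
and $\cD(a+1)$. Then $\cT_0=\cD(1)$ and
$\cT_a\otimes\cT_a\subseteq\cT_{a+1}\subseteq\cT_a$. We claim that
$N_n\in\cT_a$ for all $a$ and all $n\ge i$. For $n\ge2i$ the motive is
a sum of Tate motives, with finitely many of each weight by Theorem
\ref{thm:GW}. Suppose that the claim holds for $n+1$, and that
$N_n\in\cT_a$. The cofiber of $N_n[1]\to N_{n+1}$ is filtered by the
$N_n^{\otimes j}[j]$ with $j\ge2$. These lie in $\cT_{a+1}$, and for
$j\ge a+2$ they lie in the localizing subcategory $\cD(a+2)$. So the
cofiber, and hence $N_n$, lies in $\cT_{a+1}$. The claim follows by
induction on $a$ and descending induction on $n$.

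By cancellation, the K\"unneth map is an equivalence when one factor
is $\F(j)$. When one factor lies in $\cD(a+1)$, its source and target
vanish in weights at most $a$. The claim therefore gives the K\"unneth
formula.

Finally put $B=C(K(n+1,i))$, $E=\Sigma B$ and $E'=C(K(n,i))$. The
Amitsur complex of $B\to\M$ maps to the cochains on the bar
construction of $K(n,i)$. This is a map of cosimplicial objects
$E^{\otimes\bullet}\to E'^{\otimes\bullet}$. Both totalize to $B$, the
first because the augmentation ideal of $B$ has positive weight. The
normalized terms are the tensor powers of the augmentation ideals of
$E$ and $E'$, and only finitely many are nonzero in each weight. If
$E\to E'$ is an equivalence in weights less than $w$, then in weight
$w$ the map is an equivalence on the $j$th normalized term for every
$j\ne1$, and hence also for $j=1$. So $E\simeq E'$.
\end{proof}

We use two formal properties of $\LSym$; see \cite[\S3]{BM} and
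\cite[\S4.2]{Rak}. It preserves colimits as a functor to
$E_\infty$-algebras, and each $\LSym^d$ preserves finite
totalizations. Note also that shifting the $d$th piece of a graded
complex by a fixed even multiple of $d$ is symmetric monoidal. Raising
the cohomological degree of a class by $2j$ in this way turns
$\beta^\epsilon P^s$ into a unit multiple of $\beta^\epsilon P^{s+j}$.

\begin{proof}[Proof of Lemma \ref{lemma:Priddy}]
For $c\ge0$, the algebra $\LSym(\F[-c])$ is the free cosimplicial
commutative algebra on a class $x$ of degree $c$. Priddy \cite{Pri}
computed its cohomology. It has a simple system consisting of the
admissible words of excess at most $c$ applied to $x$, where the last
letter is now allowed to be $P^0$, which is not the identity.
Regrading the case $c=v-2w$ gives (1).

For (2), put $c=2w-v\ge1$. If $c=1$, the algebra is exterior on $g$,
and the only $\Theta$ is the empty word. Let $c\ge2$. Up to regrading,
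$L(v,w)^\vee$ is the divided power algebra on a cosimplicial vector
space representing $\F[-c]$. For a vector space $U$, the
$E_\infty$-algebra $\bigoplus_d\LSym^d(U[2])[-2d]$ is discrete, and is
naturally the divided power algebra on $U$. Totalizing, we find that
$L(v,w)^\vee$ is $\LSym(\F[2-c])$, with the $d$th summand raised in
homological degree by $2d(w-1)$. On that summand, Priddy's
$\beta^\epsilon P^s$ becomes $\beta^\epsilon Q^{d(w-1)-s}$. Under this
substitution his admissible words become the reversed words, his bound
on excess becomes $v$-allowability, and the condition $s\ge0$ on the
last letter becomes $s<w$. The classes are primitive because $g$ is.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:modtau}]
Regrade so that bidegree $(v,w)$ has cohomological degree $v-2w$.
Represent $K(2w,w)$ by a simplicial presheaf of $\F$-vector spaces.
For a finite-dimensional vector space $\Lambda$, put
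$K_\Lambda=\Lambda\otimes K(2w,w)$. By Theorem \ref{thm:GW}, the
algebra $C(K_\Lambda)/\tau$ has no cohomology in negative degrees. Its
connective cover is therefore the discrete ring $H^0$. Pulling back
the fundamental class gives a linear map $\Lambda^*\to H^0$, and hence
$E_\infty$-maps
$$\Sym(\Lambda^*)\longrightarrow H^0\longrightarrow C(K_\Lambda)/\tau ,$$
natural in $\Lambda$.

Apply this to a simplicial vector space representing $\F[c]$, with
$c\ge0$, and totalize. The result is a map
$L(2w+c,w)\to C(2w+c,w)/\tau$. In weight $w$, the map
$\Lambda^*\to H^0$ is an isomorphism, so $x$ goes to a generator of
the lowest cohomology group. We normalize it to be the fundamental
class. Naturality in the simplicial vector space shows that these maps
are compatible with $\Sigma$, and we extend them to $c<0$ by applying
$\Sigma$.

For small $J$ the operation $y_J$ is a composite of Voevodsky's stable
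operations. So the maps in the statement are defined for all $n$ and
are compatible with $\Sigma$. Since $\Sigma$ preserves tensor
products, it suffices to show that they are equivalences for
$n\ge2i$. In that case $n+|J|\ge2w(J)$ for all $J$. By Lemma
\ref{lemma:Priddy}(1), the source has a simple system consisting of
strings of large letters applied to the generators, subject to the
bound on excess. By the remark following Lemma \ref{lemma:weights},
this system maps bijectively, up to units, to the $\bar y_I$ with
$e(I)\le n$. These are a simple system for the target by Theorem
\ref{thm:GW}.
\end{proof}

\end{document}
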